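# The Berezinskii–Kosterlitz–Thouless transition for two-dimensional mean-field Bose gases

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a weakly interacting Bose gas in the two-dimensional continuum has a Berezinskii–Kosterlitz–Thouless transition, and we determine the transition temperature to leading order in the coupling constant. Below this temperature the one-particle density matrix is bounded from below by a small inverse power of the distance. Above it, the density matrix decays exponentially. Both bounds hold at fixed coupling, uniformly in the volume. The proof combines (1) a general lower bound for integer flows in a random planar environment with (2) a reconnection argument for Brownian loops. It uses neither reflection positivity, nor correlation inequalities, nor a sign condition on the Fourier transform of the interaction.

**Contents.** 1. Introduction. 2. A lower bound for integer flows. 3. Density estimates for the loop gas. 4. Exponential decay above the critical temperature. 5. Algebraic lower bound below the critical temperature. 6. Further remarks.

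## 1. Introduction

Hartree's theory describes many weakly interacting bosons by a single one-particle wave function. Lewin, Nam and Rougerie [LNR14] justified it for a very general class of interactions, when the length scale is fixed and the coupling constant is inversely proportional to the particle number. For trapped systems their result covers positive temperatures, and it gives complete Bose–Einstein condensation when the Hartree minimizer is unique.

In the thermodynamic limit the coupling constant is fixed and the volume tends to infinity. Hartree's theory may remain accurate in each bounded region, but it does not tell us whether the phases in distant regions agree. In two dimensions they do not: there is no condensation at positive temperature [Ho67, BM76]. Berezinskii [Be72] and Kosterlitz and Thouless [KT73] predicted that a phase transition occurs nevertheless, at which the decay of correlations changes from exponential to algebraic. Its temperature for a weakly interacting gas was predicted in [Po72, FH88, PRS01], and the corresponding crossover has been observed in cold atoms [Ha06].

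The aim of this paper is to prove that the transition occurs, and to confirm the leading order of its temperature, for mean-field Bose gases of arbitrarily large volume.

**The model.** Let $\Lambda=(\mathbb R/L\mathbb Z)^2$. On $\bigotimes_s^NL^2(\Lambda)$ we consider
$$H_N=\sum_{j=1}^N-\Delta_j+\lambda\sum_{1\le j<k\le N}w(x_j-x_k).$$

**Assumption on $w$.** *The function $w$ is even, measurable, bounded and supported in a disc of radius $R_w$. Moreover,*
$$w\ge0,\qquad w\ge w_0>0\ \text{ near the origin},\qquad \int_{\mathbb R^2} w=1.\tag{1.1}$$

We study the grand-canonical Gibbs state at temperature $T=1/\beta$ and chemical potential $\mu>0$. Its partition function $Z=\sum_Ne^{\beta\mu N}\operatorname{Tr}e^{-\beta H_N}$ is finite by (1.1). The kernel of its one-particle density matrix is denoted by $\gamma(x-y)=\langle a_y^*a_x\rangle$. The function $\gamma$ is even and non-negative, and $\gamma(0)$ is the density.

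For small $\lambda$ there are of order $1/\lambda$ particles per unit area, so each unit square is a mean-field system in the sense of [LNR14]. When $T$ is large, the thermally excited particles have density approximately $T\log T/(4\pi)$. Their mean-field potential equals $\mu$ when $T$ is close to
$$\boxed{T_c=\frac{4\pi\mu}{\lambda\,|\log\lambda|}.}\tag{1.2}$$
With the Hartree value $\rho=\mu/\lambda$ of the density, this is the formula $T_c\simeq4\pi\rho/|\log\lambda|$ of the physics literature.

**Phase coherence in two dimensions.** For classical planar spin models, the transition was established by Fröhlich and Spencer [FS81]. Other proofs [EL23, AHPS21] build on Lammers' delocalization theorem [La22], and Dario and Garban [DG23] treated diluted lattices. These arguments use the explicit form of the classical weights or correlation inequalities.

For the two-dimensional quantum gas, the known results include the dilute asymptotics of the free energy, in which the predicted temperature appears [DMS20], and the classical field limit in a fixed volume or trap [LNR21, FKSS22]. They do not control correlations at arbitrarily large distances. In three dimensions, proofs of condensation for the dilute hard-sphere gas in the thermodynamic limit were recently given in the preprints [OA26]. We are not aware of an earlier proof of a Berezinskii–Kosterlitz–Thouless phase for a continuum Bose gas.

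Our approach is to view $\gamma(x)$ as the cost of sending one additional world line from $0$ to $x$. By reconnecting a few world lines in each region, we obtain an integer-valued flow on a square lattice. If this flow were real-valued, the additional unit could be spread out, with strength $1/r$ at distance $r$ from its endpoints. The cost would then be a small multiple of $\log|x|$.

We show that integrality matters only on a sparse random set of defects. An isolated group of defects is removed by randomizing the circulation around it modulo one. In two dimensions this can be done at the same small cost in an annulus of any size, so after a failure one can try again in the next annulus.

**Main result.**

**Theorem 1.1 (Berezinskii–Kosterlitz–Thouless transition).** *Let $w$ be as above, and let $\mu,T_0,\eta>0$ and $0<\delta<1/2$. There are constants $\lambda_0,L_0,c,C>0$ such that the following holds for all $0<\lambda\le\lambda_0$ and all $L\ge L_0$.*

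*(i) If $T_0\le T\le(1-\delta)T_c$, then $\gamma(0)\le C/\lambda$ and*
$$\boxed{\gamma(x)\ge\frac c\lambda\,(1+|x|)^{-\eta}\qquad\text{for }|x|\le L/20.}\tag{1.3}$$

*(ii) If $(1+\delta)T_c\le T\le T_c/\delta$, then*
$$\boxed{\gamma(x)\le C\,T\,e^{-c|x|}\qquad\text{for }|x|\ge1.}\tag{1.4}$$

Here $|x|$ is the distance to the origin on the torus. There is no condition relating $L$ and $\lambda$, so both bounds pass to the thermodynamic limit at fixed coupling.

The number of particles in the constant orbital is $\int_\Lambda\gamma$. It is at least $c\lambda^{-1}L^{2-\eta}$ in case (i), and it stays bounded as $L\to\infty$ in case (ii). This is what remains, in infinite volume, of the condensation found in [LNR14, Section 3.2].

Several tools in the proof are classical. We use auxiliary variables in the manner of Edwards and Sokal [ES88], the splitting of a positive kernel [Nu78], and pairs of opposite deformations [Pf81]. Deformations that are constant on random clusters were used by Ioffe, Shlosman and Velenik [ISV02]. The organization of defects by scales comes from [FS81, Ga86], as does, from [FS81], the idea of weakening an isolated charge through the fluctuations in surrounding annuli. The new step is Lemma 2.2, which replaces the complex translations of [FS81] by a random move that keeps all weights positive.

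**Organization of the paper.** Section 2 proves the result on flows and is independent of the rest. Section 3 introduces the loop representation and gives local density estimates. Part (ii) of Theorem 1.1 is proved in Section 4 and part (i) in Section 5. Section 6 describes what is left open.

## 2. A lower bound for integer flows

Consider the graph $(\mathbb Z/\mathsf L\mathbb Z)^2$ with a fixed orientation of its edges. A *flow* is a function on the edges. Its divergence at a vertex is the outgoing flow minus the incoming flow. For a function $\varphi$ on the faces, let $\partial\varphi(e)$ be its value to the left of $e$ minus its value to the right. Then $\operatorname{div}\partial\varphi=0$.

A *dual path* is a sequence of adjacent faces, and it *crosses* the edges separating them. In this section distances are measured in the maximum norm, and edges and faces are identified with their centers.

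For a family $q=(q_e)$ of summable functions $q_e:\mathbb Z\to[0,\infty)$, put
$$\mathcal Z_q(\sigma)=\sum_{\operatorname{div}k=\sigma}\ \prod_eq_e(k_e),$$
where the sum is over integer flows. A *random flow model* is a random triple $(q,\sigma,k)$ such that, given $(q,\sigma)$, the flow $k$ has law $\mathcal Z_q(\sigma)^{-1}\mathbf 1(\operatorname{div}k=\sigma)\prod_e q_e(k_e)$. An edge $e$ is called *$\varepsilon$-flat* if
$$q_e(j)>0\quad\text{and}\quad e^{-\varepsilon}\le\frac{q_e(j+1)\,q_e(j-1)}{q_e(j)^2}\le e^{\varepsilon}\qquad\text{whenever }|j-k_e|\le1/\varepsilon .$$

**Theorem 2.1 (Cost of a unit of flow).** *For every $\eta>0$ there is $\varepsilon>0$ with the following property. Consider a random flow model such that*
$$\mathbb P(\text{no edge of }A\text{ is }\varepsilon\text{-flat})\le\varepsilon^{|A|}\qquad\text{for every set }A\text{ of edges}.\tag{2.1}$$
*Let $a,b$ be vertices at distance $d$, with $1\le d\le\mathsf L/10$. Let $\mathcal G$ be an event determined by $(q,\sigma)$, with $\mathbb P(\mathcal G)\ge1/2$. Then*
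$$\mathbb E\left[\mathbf 1_{\mathcal G}\,\frac{\sqrt{\mathcal Z_q(\sigma+\delta_a-\delta_b)\,\mathcal Z_q(\sigma-\delta_a+\delta_b)}}{\mathcal Z_q(\sigma)}\right]\ge\frac14(1+d)^{-\eta}.\tag{2.2}$$

For $q_e(j)=e^{-\varepsilon j^2/2}$ and $\sigma=0$, this is the Fröhlich–Spencer bound for the Villain model. For the Bose gas we need weights that are not even, may vanish, and depend on each other.

Throughout the proof, $m$ is a large integer, $M=m^2$ and $\varepsilon=m^{-6}$. The constants $C$ are universal.

**From integer flows to real flows.** Fix a $C^2$ function $\chi:\mathbb R\to[0,1]$ that equals $1$ on $[-M+4m,M-4m]$, vanishes outside $[-M+1,M-1]$, and satisfies $|\chi'|\le1/m$ and $|\chi''|\le1/m^2$. Starting from $k$, we make three random choices.

1. For each edge independently, choose $n_e$ uniformly among the integers with $|n_e-k_e|\le M$. Call $e$ *admissible* if there are $A_e>0$ and $\kappa_e\in\mathbb R$ such that
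$$A_ee^{\kappa_ej}\le q_e(j)\le(1+1/m)A_ee^{\kappa_ej}\qquad\text{for }|j-n_e|\le M.$$
Fix such constants as functions of $(q_e,n_e)$, and put $\kappa_e=0$ on the other edges. Every $\varepsilon$-flat edge is admissible, because $\log q_e$ is then within $\varepsilon M^2=m^{-2}$ of an affine function on this interval.

2. Choose $\theta\in[0,1)^{\text{faces}}$ with density proportional to $\exp\sum_e\kappa_e\partial\theta(e)$. Put $\psi=k+\partial\theta$ and $\chi_e=\chi(\psi_e-n_e)$.

3. Choose independent variables $V_e\in(0,1]$ with $V_e^4$ uniformly distributed. Call $e$ *open* if it is admissible and $V_e^4\le\chi_e^4A_ee^{\kappa_ek_e}/q_e(k_e)$. Otherwise call it *closed*.

An $\varepsilon$-flat edge can be closed only if $|n_e-k_e|>M-4m-1$ or $V_e^4>(1+1/m)^{-1}$. These events have probability at most $C/m$. They are independent of $(q,\sigma,k)$ and independent for different edges. Hence (2.1) gives
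$$\mathbb P(\text{all edges of }A\text{ are closed})\le(C/m)^{|A|}.\tag{2.3}$$

We regard the *state* $\zeta=(\psi,\theta)$ as an element of the group
$$\Omega=\{(\psi,\theta)\in\mathbb R^{\text{edges}}\times(\mathbb R/\mathbb Z)^{\text{faces}}:\ \psi=\partial\theta\bmod1\}.$$
Counting measure in $k$ times Lebesgue measure in $\theta$ is a translation-invariant measure $d\zeta$ on $\Omega$.

On an open edge, the weight $q_e(k_e)$ and the three choices combine, up to normalization constants, into
$$g_e(\psi_e):=A_ee^{\kappa_e\psi_e}\chi(\psi_e-n_e)^4.$$
The constraint $|n_e-k_e|\le M$ is automatic where this is nonzero. Thus an open edge contributes a function of the real number $\psi_e$ alone. If $\chi_e>0$, the bounds on $\chi$ give
$$|(\log g_e)''(\psi_e+s)|\le\frac{32}{(m\chi_e)^2}\qquad\text{for }|s|\le m\chi_e/2.\tag{2.4}$$

We shall modify the state by random moves that preserve $\operatorname{div}\psi$ and whose rules do not involve $\sigma$. The *history* $\mathfrak h$ consists of $n$, the set of closed edges, and the outcomes of the moves made so far. We maintain the following property.

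**(P)** *Given $q$, the history determines a set $\mathcal B$ of blocked edges containing the closed edges, a set $\mathcal A$ of active faces, and a function*
$$W_{\mathfrak h}(\zeta)=G_{\mathfrak h}(\psi|_{\mathcal B},\theta|_{\mathcal A})\prod_{e\notin\mathcal B}g_e(\psi_e).$$
*For every $\sigma'$, the procedure started from the measure $\mathbf 1(\operatorname{div}k=\sigma')\prod_eq_e(k_e)$ produces the measure $\mathbf 1(\operatorname{div}\psi=\sigma')W_{\mathfrak h}(\zeta)\,d\zeta$ on pairs $(\mathfrak h,\zeta)$.*

Initially (P) holds with $\mathcal B$ the closed edges and $\mathcal A$ the faces adjacent to them. Comparing total masses in (P), we obtain
$$\mathcal Z_q(\sigma')=\sum_{\mathfrak h}\int_{\operatorname{div}\psi=\sigma'}W_{\mathfrak h}(\zeta)\,d\zeta.\tag{2.5}$$
An edge will be blocked as soon as its flow is changed. At all times we therefore have
$$\chi_e\ge V_e\qquad\text{for }e\notin\mathcal B.\tag{2.6}$$

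**Removing a group of active faces.** Let $S(o,r)$ be the square of faces within distance $r$ of a face $o$. Its edges are those separating two of its faces. The *annulus* $(o,r)$ consists of the edges of $S(o,2r)$ that are not edges of $S(o,r)$.

Suppose that $r$ is a positive integer and that the history satisfies the following two conditions.

- The set $D=\mathcal A\cap S(o,2r)$ is contained in $S(o,r)$.
- Every dual path from $S(o,r)$ to a face at distance $2r$ from $o$ crosses at least $r/2$ unblocked edges.

Let $d_{\mathcal B}(f)$ be the least number of unblocked edges crossed by a dual path from $S(o,r)$ to $f$, and put $\varphi=(1-2d_{\mathcal B}/r)_+$. Then $\varphi=1$ on $D$ and $\varphi=0$ on $\mathcal A\setminus D$. The flow $\partial\varphi$ is supported on unblocked edges of the annulus, and $|\partial\varphi|\le2/r$. Define
$$\tau_t\zeta=(\psi+t\partial\varphi,\theta+t\varphi),\qquad F(\zeta)=\prod_{\partial\varphi(e)\ne0}g_e(\psi_e),\qquad \underline F(\zeta)=\min_{0\le t\le1}F(\tau_t\zeta).$$

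An *attempt* in the annulus $(o,r)$ is the following move. Choose $s$ uniformly in $[0,1]$. With probability $\underline F(\tau_{-s}\zeta)/F(\zeta)\le1$ the attempt *succeeds*: we replace $\zeta$ by $\tau_{-s}\zeta$ and remove $D$ from $\mathcal A$. Otherwise it *fails*, and $\zeta$ and $\mathcal A$ are unchanged. A failure is *tame* if
$$\sum_{e\notin\mathcal B\text{ in the annulus}}\chi_e^{-2}\le mr^2,\tag{2.7}$$
and *wild* otherwise. The history records which of the three outcomes occurred, but not $s$. In all cases we then block the edges of $S(o,2r)$.

**Lemma 2.2 (One attempt).** *An attempt preserves (P). Given $q$, $\sigma$ and the preceding history, the probability of a tame failure is at most $Cm^{-1/2}$.*

*Proof.* After a failure of either kind, $W_{\mathfrak h}$ is multiplied by a function of the flow in the annulus, which is now blocked. After a success, translation invariance of $d\zeta$ shows that the new density is
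$$\int_0^1W_{\mathfrak h}(\tau_s\zeta)\frac{\underline F(\zeta)}{F(\tau_s\zeta)}\,ds=\underline F(\zeta)\prod_{\substack{e\notin\mathcal B\\ \partial\varphi(e)=0}}g_e(\psi_e)\int_0^1G_{\mathfrak h}\big(\psi|_{\mathcal B},\theta|_{\mathcal A}+s\mathbf 1_D\big)\,ds.$$
The last integral is over a full period, so it depends on $\theta|_D$ only through the differences $\theta_f-\theta_{f'}$ with $f,f'\in D$. Modulo one, these are signed sums of $\psi_e$ over edges of $S(o,r)$, which are now blocked. This proves (P).

For integer $t$, the factor $G_{\mathfrak h}$ is invariant under $\tau_t$. Hence (P), applied before the attempt, gives
$$\mathbb E\big[F(\tau_t\zeta)/F(\zeta)\,\big|\,q,\sigma,\mathfrak h\big]\le1,\qquad t\in\mathbb Z.\tag{2.8}$$
Put $y(t)=\log F(\tau_t\zeta)$ and $t_*=\lfloor\sqrt m/4\rfloor$. If (2.7) holds, then $\chi_e\ge(r\sqrt m)^{-1}$ on the support of $\partial\varphi$. By (2.4), $|y''(t)|\le128/m$ for $|t|\le t_*$, and so
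$$t_*|y'(0)|\le e^{t_*|y'(0)|}\le e^4\,\frac{F(\tau_{t_*}\zeta)+F(\tau_{-t_*}\zeta)}{F(\zeta)}.$$
For such a state the failure probability is at most $\max_{|t|\le1}(y(0)-y(t))\le|y'(0)|+64/m$. Taking the expectation and using (2.8) concludes the proof. ∎

By (2.6), a wild failure implies that the sum of $V_e^{-2}$ over the whole annulus exceeds $mr^2$. Since $\mathbb EV_e^{-2}=2$, this event has probability at most $C/m$. For disjoint annuli these events are independent.

Now prescribe $N$ attempts in disjoint annuli. If all of them fail, at least half of the failures are of the same kind. We use successive conditioning for tame failures and independence for wild ones, and obtain
$$\mathbb P(\text{the }N\text{ prescribed attempts take place and fail})\le(Cm^{-1/4})^N.\tag{2.9}$$

**Iteration over scales.** Let $\ell_0$ be a large universal constant, chosen before $m$, and put $\ell_{i+1}=\ell_i^{3/2}$. Let $I$ be the first index with $\ell_{I+1}>\mathsf L$. We perform the stages $i=0,\dots,I-1$. Write $\mathcal A_i$ for the active set before stage $i$, and $\mathcal A_I$ for the final active set.

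An *isolated cluster* of stage $i$ is a nonempty set $D\subset\mathcal A_i$ such that
$$\operatorname{diam}D\le\ell_i,\qquad\operatorname{dist}(D,\mathcal A_i\setminus D)>\ell_{i+1}/5.$$
Its center $o$ is its first face in a fixed ordering, and we treat the clusters in the order of their centers. For each cluster we make attempts in the annuli $(o,r)$, where $r$ runs increasingly through the powers of two in $[\ell_i,\ell_i^{5/4}]$. We stop at the first success. At least $\frac15\log_2\ell_i$ radii are available.

We call $S(o,2\ell_i^{5/4})$ a *square of stage $i$*. These squares have diameter at most $4\ell_i^{5/4}$ and mutual distances at least $\ell_{i+1}/6$.

**Lemma 2.3 (Crossing).** *A dual path whose endpoints are at distance $r\ge\ell_i$ crosses at least $r/2$ distinct edges that belong to no square of a stage less than $i$.*

*Proof.* We prove the statement with $\vartheta_ir$ in place of $r/2$, where $\vartheta_0=1$ and $\vartheta_{i+1}=\vartheta_i(1-30\ell_i^{-1/4})$. For large $\ell_0$ we have $\vartheta_i\ge1/2$ for all $i$. The case $i=0$ is clear.

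Consider a path with $r\ge\ell_{i+1}$, which we may take to be self-avoiding. Each time it enters a square of stage $i$, delete its part up to its last visit to that square. After $p$ deletions there remain $p+1$ pieces, which cross no edge of a square of stage $i$. Let $\Sigma$ be the sum of their endpoint distances. Then
$$\Sigma\ge r-4p\ell_i^{5/4},\qquad\Sigma\ge(p-1)\ell_{i+1}/6,$$
so that $\Sigma\ge r(1-28\ell_i^{-1/4})$. Only the first and last pieces can have endpoint distance less than $\ell_i$. The induction hypothesis applied to the others gives at least $\vartheta_i(\Sigma-2\ell_i)\ge\vartheta_{i+1}r$ edges. ∎

This lemma shows that our attempts satisfy the two required conditions. The first follows from isolation. For the second, a closed edge in the annulus borders a face outside $S(o,r)$. That face is no longer active, so the edge belongs to a square of an earlier stage. The same is true of every other blocked edge in the annulus. We may therefore apply Lemma 2.3 to a part of the path that traverses the annulus.

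**Lemma 2.4 (Survival of active faces).** *Let $m$ be large and $0\le i\le I$. If the faces of a set $S$ have mutual distances greater than $\ell_i$, then $\mathbb P(S\subset\mathcal A_i)\le\ell_i^{-30|S|}$.*

*Proof.* For $i=0$ this follows from (2.3). Suppose that it holds for $i$, and let $S\subset\mathcal A_{i+1}$ consist of $N\ge1$ faces at mutual distances greater than $\ell:=\ell_{i+1}$. For $f\in S$ put $D_f=\mathcal A_i\cap S(f,\ell/4)$. There are two possibilities.

- The set $D_f$ contains two faces at distance greater than $\ell_i$.
- The set $D_f$ is an isolated cluster, and all its attempts have failed.

Either the first occurs for at least $9N/10$ faces of $S$, or the second occurs for at least $N/10$. In the former case we sum over the pairs of faces and use the induction hypothesis. In the latter we sum over the centers and use (2.9). This gives
$$\mathbb P(S\subset\mathcal A_{i+1})\le2^N\big(\ell^4\ell_i^{-60}\big)^{9N/10}+2^N\Big(\ell^2(Cm^{-1/4})^{\frac15\log_2\ell_i}\Big)^{N/10}.$$
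Here $\ell^4\ell_i^{-60}=\ell^{-36}$. For $m$ large, independently of $i$, the expression in the second bracket is at most $\ell^{-320}$. The sum is then at most $2^{N+1}\ell^{-32N}\le\ell^{-30N}$. ∎

*Proof of Theorem 2.1.* Call the final history *good* if $\mathcal A_I=\emptyset$ and, for each $i<I$, no face of $\mathcal A_i$ lies within distance $4\ell_{i+1}$ of $\{a,b\}$. By Lemma 2.4, the history fails to be good with probability at most $C\sum_i\ell_i^{-27}\le1/12$. For a good history, every blocked edge belongs to one of the squares, and $W_{\mathfrak h}$ depends only on $\psi$.

**Step 1. A spread-out unit flow.** Consider the planar box of vertices within distance $4d$ of $a$. Let $r_e\ge1/2$ be the distance from $e$ to $\{a,b\}$. Give each unblocked edge of the box the capacity $4/r_e$, and each blocked edge the capacity zero. We claim that, for a good history, every cut separating $a$ from $b$ in the box has capacity at least one.

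A minimal cut consists of the edges crossed by a dual path. This path either surrounds one of $a,b$ or joins two faces outside the box. Let $f$ be a face of the path closest to $\{a,b\}$, and write its distance as $t-\frac12$. Then $1\le t\le d+1$, and in both cases the path reaches distance $t$ from $f$. It thus contains a piece with endpoint distance $t$ that lies within distance $2t$ of $\{a,b\}$.

The squares of stage $i$ are at distance at least $3\ell_{i+1}$ from $\{a,b\}$, so this piece can meet one only if $\ell_{i+1}\le t$. By Lemma 2.3, or trivially if it meets no square, the piece crosses at least $t/2$ unblocked edges. Each has capacity at least $2/t$, which proves the claim.

By the max-flow min-cut theorem there is a real flow $J$, determined by the history and supported on unblocked edges of the box, such that
$$\operatorname{div}J=\delta_a-\delta_b,\qquad|J_e|\le4/r_e.$$
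Subtracting the unit flow along a path from $a$ to $b$ in the box leaves a divergence-free flow in a planar graph. Such a flow has the form $\partial\varphi$. Hence $(J,\varphi\bmod 1)\in\Omega$.

**Step 2. Conclusion.** In (2.5) with $\sigma'=\sigma\pm(\delta_a-\delta_b)$, keep only the good histories and translate by $\pm(J,\varphi)$. The Cauchy–Schwarz inequality bounds the left side of (2.2) from below by
$$\mathbb E\Bigg[\mathbf 1_{\mathcal G}\,\mathbf 1(\mathfrak h\text{ good})\prod_{J_e\ne0}\frac{\sqrt{g_e(\psi_e+J_e)\,g_e(\psi_e-J_e)}}{g_e(\psi_e)}\Bigg].\tag{2.10}$$
The inequalities $4/r_e\le mV_e/2$ hold on all edges of the box, except with probability $\sum_e(8/mr_e)^4\le1/12$. By Markov's inequality, we also have $\sum_e(r_eV_e)^{-2}\le C\log(1+d)$, except with probability $1/12$.

On these two events, (2.4) and (2.6) show that the product in (2.10) is at least
$$\exp\Big(-16\sum_e\frac{J_e^2}{(mV_e)^2}\Big)\ge(1+d)^{-C/m^2}.$$
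The intersection of all four events has probability at least $1/4$. It remains to choose $m$ with $C/m^2\le\eta$. ∎

## 3. Density estimates for the loop gas

### 3.1. Preliminaries

A dilation replaces $(w,\mu,T,L)$ by $(r^2w(r\,\cdot),r^2\mu,r^2T,L/r)$ and leaves $\lambda$ and $T/T_c$ unchanged. We may therefore assume that $1\le T\le T_c/\delta$. The relevant small parameter is
$$h:=\lambda T\le C/|\log\lambda|.$$
From now on, constants may depend on $w$, $\mu$ and $\delta$, but not on $\lambda$, $T$ or $L$. We always assume that $\lambda$ is small and $L$ is large.

A *path* $\omega$ of duration $|\omega|$ moves forward in time on $\Lambda\times(\mathbb R/\beta\mathbb Z)$. Let $\mathsf W^t_{x,x'}$ be the Brownian bridge measure with total mass $e^{t\Delta}(x,x')$. For space-time points $z=(x,s)$ and $z'=(x',s')$, put
$$\mathsf G_{z,z'}=\sum_{t>0,\ t=s'-s\bmod\beta}e^{\mu t}\,\mathsf W^t_{x,x'}.$$
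Let $\nu$ be the measure on unrooted loops induced by $\sum_{k\ge1}k^{-1}e^{\mu k\beta}\int dx\,\mathsf W^{k\beta}_{x,x}$, with initial time zero. On finite families of loops we use the measure $\Pi=\sum_n\nu^{\otimes n}/n!$.

For a family $\xi$ of paths whose positions at time $t$ are $x_1(t),x_2(t),\dots$, define
$$U(\xi)=\lambda\int_0^\beta\sum_{i<j}w(x_i(t)-x_j(t))\,dt .$$
The mutual energy of two families is $U(\xi,\xi')=U(\xi\cup\xi')-U(\xi)-U(\xi')\ge0$. The Feynman–Kac representation [Gi71] states that $\mathbb P=Z^{-1}e^{-U}\Pi$ is a probability measure and that
$$\gamma(x'-x)=\int\mathsf G_{(x,s),(x',s)}(d\omega)\,e^{-U(\omega)}\,\mathbb E\,e^{-U(\omega,\xi)}.\tag{3.1}$$
In a bounded external potential $V$, every path acquires the additional weight $e^{-\int V}$.

We shall use the following *cutting identity*. Choosing $n$ ordered points along the loops with respect to time measure, and cutting there, transforms $\Pi$ into
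$$\sum_{\pi\in S_n}\ \prod_{i=1}^ndz_i\,\mathsf G_{z_i,z_{\pi(i)}}\otimes\Pi.\tag{3.2}$$
Indeed, the first point on a loop cancels the factor $1/k$ in $\nu$, and further points split its bridge by the Markov property. The cycles of $\pi$ describe the loops that have been cut. If an open path with measure $\mathsf G_{y,z_0}$ is also present, the sum is instead over bijections from $\{y,z_1,\dots,z_n\}$ to $\{z_0,z_1,\dots,z_n\}$.

Let $X_\xi(A)$ be the total time spent by $\xi$ in $A\subset\Lambda$. We omit the index for the random family of loops. Let $A^+$ be the $R_w$-neighborhood of $A$. If $\omega$ stays in $A$ and $|\omega|\le t$ with $t\in\beta\mathbb N$, then
$$U(\omega,\xi)\le\|w\|_\infty\,h\,t\,X_\xi(A^+),\qquad U(\omega)\le\|w\|_\infty\,h\,t^2.\tag{3.3}$$

Consider a tilted probability measure $\mathbb P_\phi\propto e^{-\sum_{\omega\in\xi}\phi(\omega)}\mathbb P$. By (3.2) with $n=1$, the mean particle density at $z$ due to loops in a class $\mathcal C$ is
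$$\rho^{\mathcal C}_\phi(z)=\int_{\mathcal C}\mathsf G_{z,z}(d\omega)\,e^{-\phi(\omega)-U(\omega)}\,\mathbb E_\phi e^{-U(\omega,\xi)}.\tag{3.4}$$
Call a loop *short* if $|\omega|\le3$ and *long* otherwise, and let $X^{\rm long}$ be the occupation time of the long loops. If $\phi(\omega)\ge-|\omega|$, dropping the interaction in (3.4) gives
$$\lambda\rho_\phi^{\rm short}(z)\le\lambda\sum_{k\le3T}\Big(\frac T{4\pi k}+C\Big)\le\mu\frac T{T_c}+Ch.\tag{3.5}$$

Finally, we divide $\Lambda$ into equal square *cells* $Q$ with side of order one, small enough that $w\ge w_0$ on $Q-Q$.

### 3.2. Upper bound

**Lemma 3.1 (Exponential moments).** *We have $\gamma(0)\le C/\lambda$. If $A$ is a union of $n$ cells, then $\mathbb Ee^{X(A)}\le e^{Cn/h}$.*

*Proof.* For $0\le s\le1$, the measure $\mathbb P_s\propto e^{sX(A)}\mathbb P$ describes the Gibbs state in the potential $-s\mathbf 1_A$. Let $\gamma_s$ and $\rho_s$ be its density matrix and density, and put $\bar N=\max_Q\int_Q\rho_s$. Since $\log\mathbb Ee^{X(A)}=\int_0^1\mathbb E_sX(A)\,ds$ and $\mathbb E_sX(A)\le\beta n\bar N$, it suffices to prove that $\bar N\le C/\lambda$.

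A *window* is a piece of a long loop that starts at time zero and has duration $t_1=\beta\lceil T\rceil\in[1,2]$. Removing a window leaves an open path. By (3.1) and the Markov property,
$$\mathbb E_s\sum_{\text{windows }\omega\text{ visiting }Q}e^{U(\omega)+U(\omega,\xi\setminus\omega)}\le C\iint\gamma_s(y,x)\,\mathsf W_{x,y}^{t_1}(\omega\text{ visits }Q)\,dx\,dy.\tag{3.6}$$

The last factor is at most $Ce^{-c|x-y|^2}$. Distinguishing visits in the first and second halves of the path shows that it is also at most $Ce^{-c\operatorname{dist}(x,Q)^2}+Ce^{-c\operatorname{dist}(y,Q)^2}$. It is therefore bounded by $Cf(x)f(y)$, where $f=e^{-\operatorname{dist}(\cdot,Q)}$. As $\gamma_s$ is a positive operator, the right side of (3.6) is at most $C\int f\int f\rho_s\le C\bar N$.

On the left side we use $e^u\ge u$. Almost every point of a long loop belongs to $\lceil T\rceil$ windows. If $N_Q(t)$ counts the particles of long loops in $Q$ at time $t$, the left side is therefore at least
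$$\frac{\lambda w_0}2\,T\int_0^\beta\mathbb E_s\big[N_Q(t)(N_Q(t)-1)\big]\,dt\ge\frac{\lambda w_0}2\,n_Q(n_Q-1),$$
where $n_Q=T\,\mathbb E_sX^{\rm long}(Q)$. By (3.5), $\bar N\le\max_Qn_Q+C/\lambda$. These inequalities imply $\bar N\le C/\lambda$. ∎

### 3.3. Lower bound on the long loops

The next lemma is the only place where we use that $T$ is below $T_c$.

**Lemma 3.2 (Long loops are present).** *Assume that $T\le(1-\delta)T_c$. There are $R,c>0$ such that, for disjoint discs $B_1,\dots,B_n$ of radius $R$,*
$$\mathbb P\big(X^{\rm long}(B_j)\le c/h\text{ for all }j\big)\le e^{-cn/h}.$$

*Proof.* Put $\kappa=\delta\mu/8$ and $t_0=\kappa/(h\|w\|_\infty)$. Choose $R$ so large that the lowest Dirichlet eigenvalue of a disc of radius $R-R_w$ is at most $\kappa$. For $0\le s\le\kappa$, let $\mathbb P_s\propto\exp\big(-s\sum_jX^{\rm long}(B_j)\big)\mathbb P$. We claim that $\mathbb E_sX^{\rm long}(B_j)\ge t_0$ for every $j$.

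Suppose that this fails for some $j$. Consider a loop $\omega$ of duration $t\in[t_0-1,t_0]$ that stays in the disc of radius $R-R_w$ concentric with $B_j$. It is long, and by (3.3) and (3.5),
$$\phi(\omega)\le\kappa t,\qquad U(\omega)\le\kappa t,\qquad\mathbb E_sU(\omega,\xi)\le\big((1-\delta)\mu+Ch+\kappa\big)t\le(\mu-6\kappa)t.$$
The total bridge measure of such loops is the trace of the Dirichlet heat kernel, which is at least $e^{-\kappa t}$. There are at least $T/2$ allowed values of $t$. Formula (3.4) and Jensen's inequality now give
$$\mathbb E_sX^{\rm long}(B_j)\ge\tfrac12e^{3\kappa(t_0-1)}>t_0$$
for small $h$, which is a contradiction.

Integrating the claim over $s$ yields $\mathbb E\exp\big(-\kappa\sum_jX^{\rm long}(B_j)\big)\le e^{-\kappa nt_0}$. The lemma follows from Markov's inequality. ∎

## 4. Exponential decay above the critical temperature

Above $T_c$, very short loops create a potential larger than $\mu$. We must check that an open path cannot avoid this potential by pushing those loops away.

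*Proof of Theorem 1.1(ii).* Let $\omega$ be a path of duration $t\in\beta\mathbb N$, and put $\Phi=-\log\mathbb Ee^{-U(\omega,\xi)}\ge0$. We shall prove that
$$U(\omega)+\Phi\ge(1+\delta/2)\mu t.\tag{4.1}$$
By (3.1), this implies $\gamma(x)\le\sum_{k\ge1}e^{-\delta\mu k\beta/2}e^{k\beta\Delta}(0,x)$. Since $e^{t\Delta}(0,x)\le Ce^{-|x|^2/8t}$ for $|x|\ge1$, the bound (1.4) follows.

To prove (4.1), we may assume that $U(\omega)\le2\mu t$ and $\Phi\le2\mu t$.

**Step 1. The path spends little time in crowded regions.** By (1.1) and Jensen's inequality,
$$U(\omega)\ge\frac{w_0}2\Big(h\sum_QX_\omega(Q)^2-\lambda t\Big).$$
Hence $\sum_QX_\omega(Q)^2\le Ct/h$.

For $0\le s\le1$ let $\mathbb P_s\propto e^{-sU(\omega,\xi)}\mathbb P$, so that $\Phi=\int_0^1\mathbb E_sU(\omega,\xi)\,ds$ and $d\mathbb P_s/d\mathbb P\le e^\Phi$. Fix $s$ and a large constant $\Theta$. Call a cell *crowded* if
$$h\big(X_\omega(Q)+\mathbb E_sX(Q)\big)\ge\Theta.$$
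Let $A$ be the union of the $n$ crowded cells. Lemma 3.1 gives $\mathbb E_sX(A)\le\log\mathbb E_se^{X(A)}\le\Phi+Cn/h$. Therefore $\Theta n\le Cht+Cn$, and so $n\le Cht/\Theta$.

By the Cauchy–Schwarz inequality, the time that $\omega$ spends within distance $2R_w+1$ of $A$ is at most
$$\Big(Cn\sum_QX_\omega(Q)^2\Big)^{1/2}\le Ct/\sqrt\Theta.$$

**Step 2. The potential elsewhere.** At any other time, let $z$ be a space-time point with that time coordinate and within distance $R_w$ of the path. In (3.4), keep only the loops $\omega'$ through $z$ that have duration $t'\le\Theta^{-2}$ and stay within distance one of $z$. By (3.3), they satisfy
$$U(\omega')+sU(\omega',\omega)+\mathbb E_sU(\omega',\xi)\le C\Theta t'\le C/\Theta.$$
Their bridge measure is at least $(1-C/\Theta)/(4\pi t')$. By Jensen's inequality, the mean density under $\mathbb P_s$ satisfies
$$\lambda\rho_s(z)\ge(1-C/\Theta)\,\frac{\lambda T}{4\pi}\log\frac T{\Theta^2}\ge(1-C/\Theta)\big(1+\delta-o(1)\big)\mu,$$
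where $o(1)\to0$ as $\lambda\to0$ with $\Theta$ fixed. Since $\int w=1$, we obtain
$$\mathbb E_sU(\omega,\xi)\ge(1-C/\sqrt\Theta)\big(1+\delta-o(1)\big)\mu t.$$
Taking first $\Theta$ large and then $\lambda$ small, and integrating over $s$, proves (4.1). ∎

## 5. Algebraic lower bound below the critical temperature

We now assume that $1\le T\le(1-\delta)T_c$. Our plan is to erase a few pieces of the loops and to consider all the ways of reconnecting the remaining ones. This produces a random flow model to which Theorem 2.1 applies.

### 5.1. Cutting and reconnecting the loops

Put $\mathsf L=2\lceil L/2\rceil$ and embed $(\mathbb Z/\mathsf L\mathbb Z)^2$ in $\Lambda$, with spacing $L/\mathsf L\in[1/2,1]$. Color the vertices alternately white and black, with the origin white. Orient each edge $e=(v,u)$ from its white vertex $v$ to its black vertex $u$.

Let $R$ be as in Lemma 3.2. Write $B(v,r)$ for a Euclidean disc, and put
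$$B_u=B(u,R),\qquad D_v=B(v,R+2),\qquad R_1=R+5+R_w.$$
Fix $x$ with $|x|\le L/20$. Let $a=0$, and choose a white vertex $b\ne a$ with $|b-x|\le2$. Their lattice distance $d$ satisfies $d\le2|x|+4\le\mathsf L/10$ or, when $|x|$ is close to $L/20$, still $d\le(L/20+2)\mathsf L/L\le\mathsf L/10$. In all cases $d\le\min(2|x|+4,\mathsf L/10)$ for $L\ge40$.

**Stopped paths.** Let $z$ have its spatial coordinate in $B(v,R+1)$ and its time coordinate $s$ in $[0,\beta)$. Run Brownian motion from $z$ until it hits $\partial D_v$ or until the time $3-s$ has elapsed. Let $\mathsf H^v_z$ be its law multiplied by $e^{\mu|\omega|}$.

The endpoint $y$ is recorded with its time modulo $\beta$. Let $\varsigma_v$ be the probability law of $y$ when $z=(v,0)$. We can disintegrate
$$\mathsf H^v_z=\int\varsigma_v(dy)\,\mathsf H^v_{z,y},\qquad c\le\text{total mass of }\mathsf H^v_{z,y}\le C.\tag{5.1}$$
To see these bounds, consider the two types of endpoints.

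- At times in $[2,3]$, the Dirichlet heat kernel of $D_v$, started in $B(v,R+1)$, is comparable to the distance of the endpoint from $\partial D_v$.
- The density of the exit position and exit time is bounded above for times in $(0,3]$, and bounded below for times in $[1,2]$. After reduction modulo $\beta$, it lies between $cT$ and $CT$.

Both comparisons are uniform in $z$, which gives (5.1).

**Marks, links and the frame.** Put $p=h^{2/3}$. Independently for each edge $e=(v,u)$, place Poisson *marks* with label $e$ on the loops, at rate $p$ during the time they spend in $B_u$. The total marking rate is a function $\mathfrak m\le Cp$ of the position.

From a mark with label $(v,u)$, follow the loop until the stopping time just defined. If this piece meets no further mark and does not return to its initial mark, we call it a *link* with that label. Distinct links are disjoint.

Erase all links. At the initial point of each erased link, record a *source* of type $u$. At its final point, record a *sink* of type $v$. The remaining paths and marks, together with the sources and sinks, form the *frame* $\mathfrak f$.

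A *matching* is a bijection $\pi$ from sources to sinks that only pairs adjacent types. For a sink $y$ of type $v$, put
$$\widetilde{\mathsf H}_{z,y}(d\omega)=e^{-U(\omega,\mathfrak f)-\int_\omega\mathfrak m}\,\mathsf H^v_{z,y}(d\omega).$$

We also need *open matchings*. To form one, select a sink $y$ of type $a$, replace it by a sink of type $b$ at the spatially translated point $y+x$, and then choose a matching. For the link ending at $y+x$, we replace $\mathsf H^b_{z,y+x}$ by a measure $\mathsf H^*_{z,y}$. This is the term of $\mathsf G_{z,y+x}$ with duration in $[1,1+\beta)$, restricted to paths in $B(b,R+5)$. Its mass is also between $c$ and $C$.

**Lemma 5.1 (Reconnection).** *There is a measure $\mathsf F$ on frames such that the law of the marked loops, multiplied by $Z$, is*
$$\mathsf F(d\mathfrak f)\sum_{\text{matchings }\pi}e^{-U(\text{links})}\prod_z\widetilde{\mathsf H}_{z,\pi(z)}(d\omega_z).\tag{5.2}$$
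*If the sum is taken over open matchings instead, the total mass of (5.2) is at most $4p\beta Z\gamma(x)$.*

*Proof.* By (3.2), the law of the marked loops, multiplied by $Z$, is
$$\sum_n\frac{p^n}{n!}\sum_{\text{labels}}\ \sum_{\pi\in S_n}\ \prod_i\mathbf 1_{B_{u_i}}(z_i)\,dz_i\,\mathsf G_{z_i,z_{\pi(i)}}\otimes\Pi,$$
multiplied by $e^{-U-\int\mathfrak m}$. Let $\mathcal I$ be the set of marks that start a link. For $i\in\mathcal I$, the strong Markov property splits the corresponding piece as
$$\int\varsigma_v(dy)\,\mathsf H^v_{z_i,y}\otimes\mathsf G_{y,z_{\pi(i)}}.$$
We index the variables $(v,y)$ by $j=\pi(i)$ instead of $i$. Given $\mathcal I$ and $\pi|_{\mathcal I^c}$, the restriction $\pi|_{\mathcal I}$ is then an arbitrary bijection onto the remaining indices. It enters only through the adjacency of the types and through the links. Collecting all other factors into $\mathsf F$ gives (5.2).

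For the second statement, consider
$$Z_*=p\sum_{u\sim b}\int\varsigma_a(dy)\int_{B_u\times[0,\beta)}dz_0\int\mathsf G_{y,z_0}(d\omega)\,\mathsf H^*_{z_0,y}(d\omega')\,\Pi(d\xi)\,e^{-U(\xi\cup\omega\cup\omega')}.$$
Fix $y$ and the time coordinate of $z_0$. After integration over the spatial coordinate of $z_0$, the law of the concatenation of $\omega$ and $\omega'$ is dominated by $\mathsf G_{y,y+x}$. Thus $Z_*\le4p\beta Z\gamma(x)$, by (3.1).

Now place Poisson marks on $\omega$ and $\xi$, and repeat the first computation using the version of (3.2) with an open path. Regard $z_0$ as one more source, $\omega'$ as its link, and $y$ as a sink of type $a$. With $n$ marks including $z_0$, the coefficient is $p^n/(n-1)!$. This equals $p^n/n!$ summed over the choice of the index of $z_0$. We therefore obtain the same measure $\mathsf F$ and the sum over open matchings, except that the factor $e^{-\int_{\omega'}\mathfrak m}\le1$ is absent. ∎

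### 5.2. Reduction to a flow model

We next arrange that the weight depends only on the number of links with each label. By (3.3) and (5.1), for a sink of type $v$, the mass $\widetilde H_{z,y}$ of $\widetilde{\mathsf H}_{z,y}$ satisfies
$$\alpha_v\le\widetilde H_{z,y}\le C,\qquad\alpha_v:=c\exp\big(-ChX_{\mathfrak f}(B(v,R_1))\big).\tag{5.3}$$
This also holds for the last link of an open matching.

Write $e\approx e'$ if the white vertices of $e$ and $e'$ are within distance $2R_1$. Links with labels $e\not\approx e'$ do not interact. Let $K_e$ be the number of links with label $e$. Let $U_e$ be their energy plus half of their mutual energy with the other links. Then $U(\text{links})=\sum_eU_e$, and (3.3) gives
$$0\le U_e\le\bar U_e:=C_1h\sum_{e'\approx e}K_{e'}^2.$$

Using independent uniform random variables, we make two further choices.

- Each edge $e$ is *flagged* with probability $1-e^{U_e-\bar U_e}$. An edge is *frozen* if it is related by $\approx$ to a flagged edge.
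- Each link from $z$ to a sink $y$ of type $v$ is *retained* with probability $\alpha_v/\widetilde H_{z,y}$.

A link is *free* if it is retained and its label is not frozen. Let $k_e$ be the number of free links with label $e$. The *environment* $\mathfrak e$ consists of the frame, the flags, and all links that are not free. It determines the numbers $m_e=K_e-k_e$. It also determines the number $N_v$ of sinks, and the number $N_u$ of sources, that are left for the free links. Put $\sigma(v)=N_v$ on white vertices and $\sigma(u)=-N_u$ on black vertices, so that $\operatorname{div}k=\sigma$.

**Lemma 5.2 (The flow model).** *Put $q_e(j)=\mathbf 1(j=0)$ if $e$ is frozen. For any other edge $e=(v,u)$, put*
$$q_e(j)=\mathbf 1(j\ge0)\,\frac{\alpha_v^j}{j!}\,e^{-C_2h(j+m_e)^2},\qquad C_2=C_1\,\#\{e':e'\approx e\}.$$
*Then $(q,\sigma,k)$ is a random flow model, and*
$$4p\beta\,\gamma(x)\ge\mathbb E\left[N_b\,\frac{\mathcal Z_q(\sigma-\delta_a+\delta_b)}{\mathcal Z_q(\sigma)}\right].\tag{5.4}$$

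*Proof.* We compute the weight of $k$ in (5.2) for a fixed environment.

A flagged edge contributes $e^{-U_e}-e^{-\bar U_e}$. This involves only links with frozen labels, so it is determined by $\mathfrak e$. An unflagged edge contributes $e^{-\bar U_e}$. The product of these factors is $\prod_{e\text{ not frozen}}e^{-C_2h(k_e+m_e)^2}$, times a function of $\mathfrak e$. It does not depend on the shapes of the free links. Integrating over the shape of a free link therefore gives $\widetilde H_{z,y}\cdot\alpha_v/\widetilde H_{z,y}=\alpha_v$.

The number of ways of matching the remaining sources and sinks with prescribed counts $k$ is
$$\frac{\prod_uN_u!\,\prod_vN_v!}{\prod_ek_e!}.$$
Hence the law of $(\mathfrak e,k)$, multiplied by $Z$, has the form $\mathsf M(d\mathfrak e)\,\mathbf 1(\operatorname{div}k=\sigma)\prod_eq_e(k_e)$. This proves the first claim.

Make the same random choices for open matchings, and keep only the outcomes in which the link ending at $y+x$ is free. All the factors above are unchanged, except for the number of matchings. There are $N_a$ choices of the selected sink, after which $N_a!$ becomes $(N_a-1)!$ and $N_b!$ becomes $(N_b+1)!$. By Lemma 5.1,
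$$4p\beta Z\gamma(x)\ge\int\mathsf M(d\mathfrak e)\,(N_b+1)\,\mathcal Z_q(\sigma-\delta_a+\delta_b),$$
which implies (5.4). ∎

It remains to check that this model has few defects.

**Lemma 5.3 (Defects are sparse).** *There is $c_1>0$ with the following property. Call an edge bad if $k_e<c_1h^{-1/3}$. For every $\varepsilon>0$, if $\lambda$ is small enough, then*
$$\mathbb P(\text{all edges of }A\text{ are bad})\le\varepsilon^{|A|}\qquad\text{for every set }A.$$

*Proof.* Put $R_2=10R_1$. The set $A$ contains a subset $A'$ with $|A'|\ge c|A|$ whose black vertices are at mutual distances greater than $2R_2$. Call $e=(v,u)$ *typical* if
$$X^{\rm long}(B_u)\ge c/h\qquad\text{and}\qquad X(B(u,R_2))\le C/h.$$
This property depends only on the loops. Choose $c$ small and $C$ large. By Lemmas 3.1 and 3.2, the probability that $n$ prescribed edges of $A'$ are all atypical is at most $(2e^{-c'/h})^n$.

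Now condition on the loops. Whether $e$ is bad depends only on the marks in $B(u,R_2)$ and on the uniform variables attached to marks and edges in that disc. These events are therefore independent for $e\in A'$. For a typical edge we have the following three estimates.

1. The number $K$ of marks in $B(u,R_2)$ is Poisson with mean at most $Cp/h$. The probability that $e$ is frozen is thus at most $Ch\,\mathbb EK^2\le Ch^{1/3}$.

2. A mark on a long loop starts a link unless another mark follows within time $3$. The expected number of marks with label $e$ on long loops that fail to start a link is at most $Cp^2/h=Ch^{1/3}$.

3. By (5.3), a link with label $e$ is retained whenever the uniform variable attached to its mark is below a fixed positive constant. The number of marks with label $e$ on long loops that have this property is Poisson with mean at least $2c_1h^{-1/3}$, for a suitable $c_1>0$. By Chebyshev's inequality, it is below $c_1h^{-1/3}$ with probability at most $Ch^{1/3}$.

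A typical edge is therefore bad with conditional probability at most $Ch^{1/3}$. Summing over the set of atypical edges in $A'$, we find
$$\mathbb P(\text{all edges of }A\text{ are bad})\le\big(2e^{-c'/h}+Ch^{1/3}\big)^{|A'|}.$$
This proves the lemma. ∎

### 5.3. Proof of Theorem 1.1(i)

The bound on $\gamma(0)$ is contained in Lemma 3.1. For (1.3) we may assume that $\eta\le1$. Let $\varepsilon\le1/4$ be given by Theorem 2.1.

An edge that is not bad is not frozen. For $|j-k_e|\le1/\varepsilon$ and small $\lambda$, it satisfies
$$\left|\log\frac{q_e(j+1)\,q_e(j-1)}{q_e(j)^2}\right|\le\frac1j+2C_2h\le\varepsilon.$$
It is thus $\varepsilon$-flat, and Lemma 5.3 gives (2.1). The same lemma, applied to one edge at $a$ and one edge at $b$, shows that the event
$$\mathcal G=\{\min(N_a,N_b)\ge c_1h^{-1/3}\}$$
has probability at least $1/2$. This event is determined by $\sigma$.

Inequality (5.4) also holds with $(a,b,x)$ replaced by $(b,a,-x)$, for the same flow model, and $\gamma(-x)=\gamma(x)$. We average the two inequalities, bound the arithmetic mean from below by the geometric mean, and apply Theorem 2.1. This gives
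$$4p\beta\,\gamma(x)\ge\frac{c_1}4\,h^{-1/3}(1+d)^{-\eta}.$$
Since $p\beta=\lambda h^{-1/3}$ and $1+d\le5(1+|x|)$, we obtain (1.3). ∎

## 6. Further remarks

**Remark 6.1 (The critical window).** Theorem 1.1 confines the change from algebraic to exponential behavior to the temperatures $(1+o(1))T_c$. It does not describe that window. In particular, we do not prove the predicted jump of the superfluid density, or identify the constant inside the logarithm computed numerically in [PRS01].

**Remark 6.2 (The exponent).** We obtain an arbitrarily small exponent $\eta$ as $\lambda\to0$. We do not prove the expected value $T/(4\pi\rho_s)$, where $\rho_s$ is the superfluid density.

**Remark 6.3 (Very low temperatures).** The temperature $T_0$ is arbitrary, but $\lambda_0$ depends on it. Our estimates are therefore not uniform as $T\to0$ at fixed coupling. The restriction comes from Sections 3 and 5, which use $\beta\le1$. Theorem 2.1 makes no reference to the temperature or to the interaction.
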